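\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Lagrangian cosets and the squares represented by binary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Equations $z^m=F(x,y)$, to be solved in coprime integers $x$ and $y$,
do not in general obey the Hasse principle. We prove that one case is
exceptional: every primitive integral binary cubic form of nonzero
discriminant takes a nonzero square value at infinitely many coprime
pairs. More generally, over the integers of a global field of
characteristic not $2$, every finite flat, generically \'etale divisor
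of degree three on a $\PP^1$-bundle is met with even multiplicities by
infinitely many sections. No good reduction or tameness is assumed. We
also show that for every other degree $n\geq 2$ and exponent $m\geq2$
some primitive form represents no $m$-th power at coprime integers.
\end{abstract}

\section{Introduction}

In \cite{DG}, Darmon and Granville studied the equation
\[
z^m=F(x,y),\qquad \gcd(x,y)=1,
\]
where $F$ is an integral binary form. If $F$ has degree $n$ and nonzero
discriminant, they proved that there are finitely many solutions
whenever $n(1-1/m)>2$. The opposite inequality, known as the spherical
case, holds for quadratic forms, and among forms of higher degree only
for cubic forms with $m=2$. The solutions of a spherical equation come
in parametrized families (see \cite{Beu}), and the difficulty is to
decide whether there are any. Local conditions do not always decide
this. Counterexamples involving quadratic forms are given in
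\cite[\S 8]{DG}, and by Bhargava and Poonen \cite{BP}, who interpret
such problems in terms of integral points on stacky curves.

For forms of odd degree and $m=2$, the work of Simon \cite{Sim} and
Swaminathan \cite{Swa} relates solutions to square roots of the class
of the inverse different of an order $R_F$ attached to $F$. Swaminathan
uses this to show that most forms of large odd degree, with a fixed
leading coefficient which is not $\pm$ a square, admit no solution. His
theorems on insolubility begin in degree $11$. When $R_F$ is maximal,
the different has a square root in the class group by a theorem of
Hecke \cite[Theorem 176]{Hec}. This fails for general orders, already
in degree three: Simon's example \cite[\S 4]{Sim} is the primitive form
$7x^3+10x^2y+5xy^2+6y^3$.

The closest earlier results on cubic forms are those of Santens
\cite{San}. The equation $z^2=F(x,y)$ defines a stacky curve of
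signature $(0;2,2,2)$, and he proves that the Brauer--Manin obstruction
is the only obstruction to its integral points [{\it ibid}, Corollary
1.3]. He also proves, by way of the theta group of an elliptic curve,
that a {\it smooth and tame} proper model of such a curve always has an
integral point [{\it ibid}, Theorem 1.4(3)]. For $F\in\Z[x,y]$ this
gives a solution after $2$ and the discriminant of $F$ have been
inverted. It does not give one over $\Z$, where the model is never
tame.

We settle the question over $\Z$ for all {\bf primitive} cubic forms,
that is, those whose coefficients have no common factor. The
discriminant may be divisible by arbitrary prime powers, and $R_F$ need
not satisfy Hecke's theorem.

In \S\ref{secfrob} we regard $\Q[X]/F(X,1)$ as a Frobenius algebra and
use its linear form to write down a family of conics, indexed by a
group of square classes. In \S\ref{secweil} we recall why the local
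solubility of these conics is a quadratic function on that group. The
main step is \S\ref{seclocal}: at every prime, however bad, the classes
of local solutions contain a coset of a maximal isotropic subgroup. The
coset is supplied, with one exception, by an elliptic curve which
varies with the prime. In \S\ref{secglobal} reciprocity shows that any
such system of cosets contains a global class. These steps are combined
in \S\ref{secmain}, and over $\Z$ the outcome reads:

\medskip\noindent
{\bf Theorem \ref{thforms}} \ {\it If $F\in\Z[x,y]$ is a primitive
cubic form of nonzero discriminant, then $F(x,y)$ is a nonzero square
for infinitely many coprime pairs $(x,y)$.}
\medskip

\noindent
For example, Simon's form takes the value $4$ at $(-1,1)$, and
$5x^3+7y^3$ takes the value $1067^2$ at $(61,8)$. We deduce the theorem
from a statement over global fields, theorem \ref{thsections}, which
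removes both smoothness and tameness from Santens's existence theorem
in signature $(0;2,2,2)$. It follows that more than $92.7\%$ of all
integral binary cubic forms represent a square at coprime integers. We
also give an application to the $4$-torsion of elliptic curves.

Section \ref{secother} shows that primitivity cannot be dropped, and
that nothing similar happens in any other degree or for any other
exponent:

\medskip\noindent
{\bf Theorem \ref{thother}} \ {\it If $n,m\geq2$ and $(n,m)\neq(3,2)$,
then some primitive form of degree $n$ and nonzero discriminant
represents no $m$-th power at coprime integers. If $\gcd(n,m)=1$, the
form can be chosen so that there is no local obstruction.}

\section{Cubic Forms and Frobenius Algebras}\label{secfrob}

Let $K$ be a field of characteristic not $2$. For a commutative ring
$B$ we abbreviate $B^\times/B^{\times2}$ to $B^\times/2$. Let $F\in
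K[x,y]$ be a cubic form of nonzero discriminant with $a:=F(1,0)\neq0$.
Put $g(X)=F(X,1)/a$ and $A=K[X]/(g)=K[\theta]$, and let $N\colon A\to
K$ be the norm. Then
\begin{equation}\label{eqnorm}
F(x,y)=aN(x-\theta y).
\end{equation}
Define a linear form $f\colon A\to K$ by
\[
f(c_0+c_1\theta+c_2\theta^2)=c_2 .
\]
The Gram matrix of $(\alpha,\beta)\mapsto f(\alpha\beta)$ in the basis
$1,\theta,\theta^2$ has determinant $-1$. Thus $(A,f)$ is a Frobenius
algebra, and the kernel of $f$ contains no nonzero ideal. That kernel
consists exactly of the elements $x-\theta y$. By Euler's formula
$\mathrm{Tr}(\alpha)=f(g'(\theta)\alpha)$, the form $f$ differs from
the trace by the different $g'(\theta)$. This element is a unit, so $A$
is semisimple, and remains so over any extension of $K$.

Let $H(K)\subset A^\times/2$ be the subgroup of classes of square norm.
Since $N(\lambda)=\lambda^3$ for $\lambda\in K$, we have
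\begin{equation}\label{eqsplit}
A^\times/2\;=\;(K^\times/2)\times H(K).
\end{equation}
The projection to $H(K)$ sends $\alpha$ to the class $[\alpha]$ of
$\alpha N(\alpha)$, and $[\alpha]=[\beta]$ if and only if
$\alpha\in\beta K^\times A^{\times2}$. Write $P^\circ(K)$ for the set
of points of $\PP^1(K)$ at which $F\neq0$. The {\bf descent map} is
\[
\kappa\colon P^\circ(K)\to H(K),\qquad (x:y)\mapsto[x-\theta y].
\]

Let $t\in A^\times$ have square norm. The ternary quadratic form
\[
Q_t(\xi)=f(t\xi^2)
\]
on $A$ has determinant $-N(t)$, and up to isometry it depends only on
the class of $t$ in $H(K)$. Let $C_t$ be the smooth conic $Q_t=0$. For
$\xi$ on $C_t$ we may write $t\xi^2=x-\theta y$, and $(x,y)\neq(0,0)$
because there are no nilpotents. This defines a morphism
\[
\varphi_t\colon C_t\to\PP^1,\qquad \xi\mapsto(x:y),
\]
given by quadratic forms in $\xi$. Its fibers have at most four points.

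\begin{prop}\label{prdescent}
A point $p\in P^\circ(K)$ satisfies $\kappa(p)=[t]$ if and only if
$p\in\varphi_t(C_t(K))$.
\end{prop}

\begin{proof}
Let $p=(x:y)$. The element $x-\theta y$ is a unit by \eqref{eqnorm},
and it lies in the kernel of $f$. Each condition therefore says that
$x-\theta y=\lambda t\xi^2$ for some $\lambda\in K^\times$ and $\xi\in
A$.
\end{proof}

\section{The Hilbert Pairing and the Weil Index}\label{secweil}

In this section and the next, $K$ is a local field of characteristic
not $2$, possibly archimedean. Let $|\cdot|_K$ be its normalized
absolute value, so that $|2|_{\mathbb C}=4$. Then $K^\times/2$ has
order $4/|2|_K$. Write $A=A_1\times\dots\times A_r$ as a product of
fields. Since $\prod_i|2|_{A_i}=|2|_K^3$, we get from \eqref{eqsplit}
\begin{equation}\label{eqorder}
\#H(K)=\bigl(2^{r-1}/|2|_K\bigr)^2 .
\end{equation}

The product of Hilbert symbols
$\langle\alpha,\beta\rangle=\prod_i(\alpha_i,\beta_i)_{A_i}$ is a
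nondegenerate symmetric pairing on $A^\times/2$ with values $\pm1$. For
$\lambda\in K^\times$ we have
$\langle\lambda,\beta\rangle=(\lambda,N\beta)_K$. So the decomposition
\eqref{eqsplit} is orthogonal, and the pairing is nondegenerate on
$H(K)$.

Define $q\colon H(K)\to\{\pm1\}$ by $q(t)=1$ if $C_t(K)\neq\emptyset$,
and $q(t)=-1$ otherwise.

\begin{prop}\label{prquad}
For $s,t\in H(K)$ we have $q(st)=q(s)\,q(t)\,\langle s,t\rangle$.
\end{prop}

This is known. Such quadratic refinements are studied in \cite{ONe,PR},
and Shnidman and Siad \cite{SS} use this one to prove Hecke's theorem
for cubic extensions. We include a proof which treats all local fields
at once.

\begin{proof}
We use the following properties of the Weil index (\cite[Chapter
II]{Wei}; see also \cite[Appendix]{Rao}). Let $\chi$ be a nontrivial
additive character of a local field $K'$ of characteristic not $2$, and
let $Q$ be a nondegenerate quadratic form over $K'$. The index
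$\gamma(\chi\circ Q)\in\mathbb C^\times$ depends only on the function
$\chi\circ Q$ on the underlying locally compact group, and it is
multiplicative in orthogonal sums. The ratio
$\gamma_\chi(b)=\gamma(\chi(bx^2))/\gamma(\chi(x^2))$ depends only on
the square class of $b$, and
\begin{equation}\label{eqweil}
\gamma_\chi(bc)=\gamma_\chi(b)\,\gamma_\chi(c)\,(b,c)_{K'} .
\end{equation}

Fix such a character $\chi$ of $K$. Since $Q_t$ has determinant $-1$
modulo squares, it is isometric to a diagonal form with entries
$b,c,-bc$. This form is isotropic exactly when $(b,c)_K=1$, so
$q(t)=(b,c)_K$. Using \eqref{eqweil} twice, and $(bc,-bc)_K=1$, we find
\[
\gamma(\chi\circ Q_t)=\gamma(\chi(x^2))^3\,\gamma_\chi(-1)\,q(t).
\]
Now $q(1)=1$, because $f(1)=0$. Hence $q(t)=\gamma(\chi\circ
Q_t)/\gamma(\chi\circ Q_1)$.

Each $A_i$ is an ideal of $A$, so $f$ does not vanish on it, and
$\chi_i=\chi\circ f|_{A_i}$ is a nontrivial character of $A_i$. We have
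$\chi(Q_t(\xi))=\prod_i\chi_i(t_i\xi_i^2)$, and therefore
\[
q(t)=\prod_i\gamma_{\chi_i}(t_i).
\]
The result follows from \eqref{eqweil} applied to each $A_i$.
\end{proof}

\section{Elliptic Curves and Lagrangian Cosets}\label{seclocal}

By a {\bf Lagrangian coset} we mean a coset $cL\subset H(K)$ of a
subgroup $L$ such that $L=L^\perp$ and $q=1$ on all of $cL$.

\begin{prop}\label{prhalf}
If a coset $cL$ lies in the image of $\kappa$ and $(\#L)^2=\#H(K)$,
then it is Lagrangian.
\end{prop}

\begin{proof}
By proposition \ref{prdescent}, $q=1$ on $cL$. For $\lambda,\mu\in L$,
proposition \ref{prquad} gives
\[
1=q(c\lambda\mu)=q(\mu)\langle c\lambda,\mu\rangle .
\]
Dividing by the same identity for $\lambda=1$, we get
$\langle\lambda,\mu\rangle=1$. So $L\subset L^\perp$, and the two
groups have the same order.
\end{proof}

Suppose for the moment that $K$ is nonarchimedean, with valuation $v$,
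valuation ring $R$ and maximal ideal $\m$. Let $\Lambda\subset K^2$ be
an $R$-lattice, and call the vectors of $\Lambda\setminus\m\Lambda$
primitive. There is a multiple $G\in K^\times F$, unique up to a unit,
which is a primitive form over $R$ when written in a basis of
$\Lambda$. We call $p\in P^\circ(K)$ {\bf even} (for $\Lambda$) if
$v(G(P))$ is even for a primitive vector $P$ representing $p$. The even
points form an open subset of $\PP^1(K)$.

\begin{prop}\label{prlocal}
Let $K$ be a local field of characteristic not $2$.
\begin{description}
\item[(i)] The image of $\kappa$ contains a Lagrangian coset.
\item[(ii)] If $K$ is nonarchimedean, then for every lattice $\Lambda$
the image under $\kappa$ of the set of even points contains a
Lagrangian coset.
\end{description}
\end{prop}

\begin{proof}
(i) Let $P_0=(x_0,y_0)$ and $P_1=(x_1,y_1)$ be any basis of $K^2$ with
$F(P_0)\neq0$. Put $c=x_0-\theta y_0\in A^\times$ and
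$\theta'=-(x_1-\theta y_1)/c$. For $(x,y)=XP_0+P_1$ we have
\[
x-\theta y=c\,(X-\theta'),\qquad F(x,y)=F(P_0)\,h(X),
\]
where $h(X)=N(X-\theta')$. The monic cubic $h$ is separable because $F$
is, so $A=K[\theta']\cong K[X]/(h)$. Consider the elliptic curve
\[
E\colon\ Z^2=h(X).
\]
There is an injective homomorphism $E(K)/2E(K)\to H(K)$ which sends
$(X,Z)$ to the class of $X-\theta'$ whenever $Z\neq0$ \cite[\S
15]{Cas}. Let $L$ be its image. We have
\[
\#L=\#E(K)[2]\,/\,|2|_K=2^{r-1}/|2|_K ;
\]
see \cite[Lemma I.3.3]{Mil} for nonarchimedean $K$, the archimedean
cases being immediate. By \eqref{eqorder}, $(\#L)^2=\#H(K)$.

The group $2E(K)$ is infinite, so each of its cosets contains a point
$(X,Z)$ with $Z\neq0$. The point $p_X$ represented by $XP_0+P_1$ then
lies in $P^\circ(K)$, and $\kappa(p_X)=[c]\,[X-\theta']$. Thus the
points $p_X$ realize the whole coset $[c]L$, which is Lagrangian by
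proposition \ref{prhalf}.

(ii) Suppose first that $G(P_0)$ is a unit for some $P_0\in\Lambda$.
Extend $P_0$ to a basis $P_0,P_1$ of $\Lambda$ and carry out the
construction above. Then $h(X)=G(XP_0+P_1)/G(P_0)$ is monic with
coefficients in $R$. We claim that every $p_X$ is even. If $v(X)\geq0$,
then $XP_0+P_1$ is primitive, and
\[
G(XP_0+P_1)=G(P_0)Z^2
\]
has even valuation. If $v(X)<0$, then $P_0+X^{-1}P_1$ is a primitive
representative of $p_X$. It is congruent to $P_0$ modulo $\m\Lambda$,
so $G$ takes a unit value on it. This proves (ii) in the first case.

Otherwise the reduction of $G$, which is a nonzero cubic form, vanishes
at every point of $\PP^1(R/\m)$. Then $R/\m=\F_2$ and the three zeros
are simple. By Hensel's lemma $G$ is a product of three linear forms.
After rescaling two of them by units, we can write
\[
G=u\,\ell_1\ell_2(\ell_1+\ell_2),
\]
where $u\in R^\times$ and $\ell_1,\ell_2$ are coordinates on $\Lambda$.
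Accordingly $A=K^3$, and $x-\theta
y=c\cdot(\ell_1,\ell_2,\ell_1+\ell_2)$ for a constant $c\in A^\times$.

Let $\Delta\in R^\times$ be such that $K(\sqrt\Delta)$ is the
unramified quadratic extension of $K$, and put
\[
L=\bigl\{[(b,d,1)] : b\in R^\times,\ d\in\{1,\Delta\}\bigr\}.
\]
The map $(b,d)\mapsto[(b,d,1)]$ is an isomorphism $(K^\times/2)^2\to
H(K)$, so $L$ is a subgroup with $(\#L)^2=\#H(K)$. Units are norms from
unramified extensions, so $(b,d)_K=1$ for $b$ and $d$ as in the
definition of $L$. The conic
\[
b\xi_1^2+d\xi_2^2=\xi_3^2
\]
therefore has infinitely many $K$-points. Choose one with
$\xi_1\xi_2\xi_3\neq0$, scaled so that $\min(v(\xi_1),v(\xi_2))=0$. The
vector $P$ with $\ell_1(P)=b\xi_1^2$ and $\ell_2(P)=d\xi_2^2$ is
primitive, and $G(P)=ubd(\xi_1\xi_2\xi_3)^2$. So $P$ represents an even
point, whose image under $\kappa$ is $[c]\,[(b,d,1)]$. The even points
thus realize all of $[c]L$, and proposition \ref{prhalf} applies again.
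\end{proof}

\section{Reciprocity over a Global Field}\label{secglobal}

Now let $k$ be a global field of characteristic not $2$, and use the
notation of \S\ref{secfrob} with $K=k$. A subscript $v$ indicates the
corresponding object over the completion $k_v$. Call a finite nonempty
set $T$ of places of $k$ {\bf large} if
\begin{itemize}
\item it contains the archimedean places and the places above $2$;
\item the coefficients of $g$ are $T$-integers, and $a$ and the
discriminant of $g$ are $T$-units;
\item the ring of $T$-integers in each field factor of $A$ is a
principal ideal domain.
\end{itemize}
Every finite set of places is contained in a large one. Fix a large
$T$. For $v\notin T$ the element $g'(\theta)$ is a unit of
$\OO_v[\theta]$. So $\OO_v[\theta]$ is the maximal order of $A_v$, and
its reduction modulo $\m_v$ is semisimple.

Put $V=\prod_{v\in T}H(k_v)$, with the product pairing and the function
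$q=\prod_{v\in T}q_v$. Let $U\subset V$ be the image of the group of
$T$-units of $A$ whose norm is a square in $k$.

\begin{prop}\label{prunits}
We have $U=U^\perp$. If $t$ is a $T$-unit of square norm, then
$C_t(k_v)\neq\emptyset$ for all $v\notin T$, and $q(t)=1$.
\end{prop}

\begin{proof}
Let $W$ be the image of all $T$-units of $A$ in $\prod_{v\in
T}A_v^\times/2$. We recall the standard proof that $W=W^\perp$. It
suffices to treat one field factor $A_i$. Let $s$ be the number of its
places above $T$. The product of its local square class groups at these
places has order $4^s$, by the product formula for $2$. Its group of
$T$-units modulo squares has order $2^s$, by the unit theorem. This
group injects into the product. Indeed, the square root of an element
of the kernel generates an extension which is unramified everywhere and
split above $T$, and such an extension is trivial by class field
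theory. Finally, the image is isotropic by Hilbert reciprocity, since
units pair trivially outside $T$. Comparing orders gives $W=W^\perp$.

In particular $U\subset U^\perp$. Conversely, let $c\in V$ be
orthogonal to $U$. For each $T$-unit $w$, the element $c$ is orthogonal
to $[w]\in U$ and to the scalar $N(w)$, and hence to $w$. So $c\in W$,
and $c=[c]$ lies in $U$.

For $v\notin T$ the form $Q_t$ is unimodular on $\OO_v[\theta]$, and
the residue characteristic is odd. A smooth conic over a finite field
has a point, so Hensel's lemma gives $C_t(k_v)\neq\emptyset$. By
Hilbert reciprocity, $C_t$ fails to have local points at an even number
of places. All of these lie in $T$, so $q(t)=1$.
\end{proof}

The next result plays the part of Hecke's theorem. It places no
compatibility condition on the cosets chosen at different places.

\begin{prop}\label{prmeet}
For each $v\in T$ let $c_vL_v\subset H(k_v)$ be a Lagrangian coset.
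Then there is a $T$-unit $t\in A$ of square norm whose class lies in
$c_vL_v$ for every $v\in T$. Moreover, $C_t\cong\PP^1$ over $k$.
\end{prop}

\begin{proof}
Put $c=(c_v)$ and $L=\prod_vL_v$, so that $L=L^\perp$ and $q=1$ on
$cL$. Let $\lambda\in U\cap L$. Then $q(c)=q(c\lambda)=1$, and
$q(\lambda)=1$ by proposition \ref{prunits}. Proposition \ref{prquad}
gives $\langle c,\lambda\rangle=1$. Hence
\[
c\in(U\cap L)^\perp=U^\perp L^\perp=UL ,
\]
which says that $U$ meets $cL$. Let $t$ be a $T$-unit of square norm
representing an element of the intersection. The conic $C_t$ has local
points at the places of $T$ because $q_v=1$ on $c_vL_v$, and at all
other places by proposition \ref{prunits}. By the Hasse--Minkowski
theorem it has a $k$-point.
\end{proof}

\section{The Squares Represented by a Cubic Form}\label{secmain}

Let $k$ be a global field of characteristic not $2$. Let $B$ be a
nonempty open subscheme of $\mathrm{Spec}\,\OO_k$, or, in the function
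field case, of the smooth projective curve of $k$. Let $\mathcal E$ be
a vector bundle of rank two on $B$, and $\PP(\mathcal E)$ its bundle of
lines.

\begin{thm}\label{thsections}
Let $D\subset\PP(\mathcal E)$ be an effective divisor which is finite
and flat of degree three over $B$, with \'etale generic fiber. There
are infinitely many sections $\sigma\colon B\to\PP(\mathcal E)$, not
contained in $D$, such that every multiplicity of the divisor
$\sigma^*D$ is even.
\end{thm}

Such sections lift to integral points of the square root stack of
$\PP(\mathcal E)$ along $D$. When $D$ is \'etale over $B$ and $2$ is
invertible on $B$, the existence of an integral point is due to Santens
\cite[Theorem 1.4(3)]{San}.

\begin{proof}
Choose coordinates on the generic fiber of $\mathcal E$ such that
$(1:0)\notin D$, and let $F\in k[x,y]$ be an equation for $D$ over $k$.
For a closed point $v$ of $B$, let $\Lambda_v\subset k_v^2$ be the
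lattice given by $\mathcal E$. Since $D$ contains no fiber, it is cut
out over $\OO_v$ by a multiple $G_v$ of $F$ which is primitive on
$\Lambda_v$. Sections correspond to points of $\PP^1(k)$. For a point
of $P^\circ(k)$, the multiplicity of $\sigma^*D$ at $v$ is $v(G_v(P))$,
where $P\in\Lambda_v$ is a primitive representative. We must therefore
find infinitely many points of $P^\circ(k)$ which are even for every
$\Lambda_v$.

Choose a large set $T$ containing the places not in $B$, and such that
$\Lambda_v=\OO_v^2$ for $v\notin T$. For $v\notin T$ we may take
$G_v=F$. For $v\in T$, let $\Sigma_v$ be the set of even points if
$v\in B$, and all of $P^\circ(k_v)$ otherwise. By proposition
\ref{prlocal}, each $\kappa(\Sigma_v)$ contains a Lagrangian coset.
Apply proposition \ref{prmeet} to these cosets to obtain $t$.

By proposition \ref{prdescent}, the open set
$\Omega_v=\varphi_t^{-1}(\Sigma_v)\subset C_t(k_v)$ is nonempty for
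each $v\in T$. Since $C_t\cong\PP^1$, weak approximation provides
infinitely many $\xi\in C_t(k)$ lying in every $\Omega_v$. For such a
$\xi$, the point $\varphi_t(\xi)$ lies in $P^\circ(k)$ and is even at
each place of $T$ which belongs to $B$.

Let $v\notin T$. Scale $\xi$ by an element of $k_v^\times$ so that it
lies in $\OO_v[\theta]$ and is nonzero modulo $\m_v$. The reduction of
$\OO_v[\theta]$ has no nilpotents and $t$ is a unit, so
$t\xi^2=x-\theta y$ is also nonzero modulo $\m_v$. Thus $(x,y)$ is a
primitive vector of $\OO_v^2$, and
\[
F(x,y)=aN(t)N(\xi)^2
\]
has even valuation. So $\varphi_t(\xi)$ is even at $v$ as well. As
$\varphi_t$ has finite fibers, we obtain infinitely many points.
\end{proof}

\begin{thm}\label{thforms}
Let $F\in\Z[x,y]$ be a primitive cubic form of nonzero discriminant.
Then $F(x,y)$ is a nonzero square for infinitely many coprime pairs
$(x,y)$. For large $M$, the number of these with $|x|,|y|\leq M$ is at
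least $c_FM^{1/2}$, where $c_F>0$.

The first assertion holds, with infinitely many ratios $(x:y)$, over
any ring of $S$-integers of $k$ which is a principal ideal domain.
\end{thm}

\begin{proof}
Since $F$ is primitive, the divisor $F=0$ in $\PP^1$ is finite and flat
over the ring in question. Represent a section given by theorem
\ref{thsections} by a coprime pair $(x,y)$. Then $F(x,y)=uz^2\neq0$ for
a unit $u$, and $F(ux,uy)=(u^2z)^2$.

For the count, identify $C_t$ with $\PP^1_\Q$. The conditions
$\xi\in\Omega_v$ hold for all primitive integer vectors in a suitable
sector and a suitable primitive residue class. They are therefore
satisfied by $\gg Y^2$ points of height at most $Y$. The map
$\varphi_t$ is now given by binary quartic forms, so these points have
images of height $\ll Y^4$, and at most four of them have the same
image.
\end{proof}

In particular, if $a$ and $b$ are coprime nonzero integers, then
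$ax^3+by^3=z^2$ has infinitely many solutions with $\gcd(x,y)=1$. We
record two further consequences.

\begin{prop}
Order integral binary cubic forms by the largest absolute value of a
coefficient. Those which represent a nonzero square at coprime integers
have lower density at least $\pi^4/105>0.927$.
\end{prop}

\begin{proof}
The conclusion of theorem \ref{thforms} passes from $F$ to $e^2F$ for
every integer $e\geq1$. Forms of content $e^2$ have density
$e^{-8}/\zeta(4)$, and forms of discriminant zero have density zero.
Summing over $e$ gives $\zeta(8)/\zeta(4)=\pi^4/105$.
\end{proof}

\begin{prop}
Let $A$ be a cubic number field of discriminant $d$. There are elliptic
curves $E/\Q$, with infinitely many $j$-invariants, such that a point
of order two of $E$ generates $A$ and $\Q(E[4])$ is unramified at every
prime not dividing $2d$.
\end{prop}

\begin{proof}
Let $1,\omega_1,\omega_2$ be a basis of $\OO_A$. The characteristic
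polynomial $h$ of $\alpha=x\omega_1+y\omega_2$ has discriminant
$dF(x,y)^2$, where $F$ is the index form. This is a cubic form of
discriminant $d$, and it is primitive because $\OO_A$ is maximal
\cite[\S 15]{DF}. Take $x,y$ coprime with $F(x,y)=z^2\neq0$. The curve
$E\colon Z^2=h(X)$ has discriminant $16dz^4$, and $(\alpha,0)$ is a
point of order two.

Let $p\nmid2d$. If $p\nmid z$, then $E$ has good reduction at $p$.
Suppose $p\mid z$. If $h$ had a triple root $e\in\F_p$, then $\alpha-e$
would be nilpotent in the reduced ring $\OO_A/p$, hence zero, contrary
to $\gcd(x,y)=1$. So $E$ has multiplicative reduction, and its Tate
parameter has valuation $4v_p(z)$. Since $p$ is odd, the fourth roots
of unity and of the Tate parameter are unramified at $p$, and so is
$E[4]$. Finally, $j(E)$ is a nonconstant rational function of $(x:y)$,
so it takes infinitely many values.
\end{proof}

\section{Other Degrees and Exponents}\label{secother}

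We first show that primitivity in theorem \ref{thforms} cannot be
replaced by local solubility. The argument is an instance of the class
group obstruction of \cite[\S 8]{DG} and \cite{Sim}.

\begin{prop}
Let $F=2(x^3+4xy^2-y^3)$. The equation $z^2=F(x,y)$ has a nonzero real
solution, and a solution with $(x,y)$ primitive over every $\Z_p$. It
has no solution in integers with $\gcd(x,y)=1$.
\end{prop}

\begin{proof}
The values $F(2,0)=4^2$ and $F(3,-3)=18^2$ give the local solutions.
Let $\theta^3+4\theta-1=0$. The ring $\Z[\theta]$ is the maximal order
of the cubic field of discriminant $-283$, which has class number $2$
\cite[Appendix B]{Coh}. Indexing prime ideals by their norms, we have
$(2)=\p_2\p_4$, $(3)=\p_3\p_9$ and $(1+\theta)=\p_2\p_3$. The Minkowski
bound is less than $5$, so $\p_2$ generates the class group and is not
principal.

A solution would give $N(x-\theta y)=2w^2$ with $w\in\Z$. Since $x$ and
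$y$ are coprime, $\Z[\theta]/(x-\theta y)$ is a cyclic group. So
$x-\theta y$ has at most one prime divisor above each rational prime,
and that divisor has degree one. Hence $(x-\theta y)=\p_2\mathfrak b^2$
for an ideal $\mathfrak b$. But $\mathfrak b^2$ is principal and $\p_2$
is not.
\end{proof}

\begin{thm}\label{thother}
Let $n,m\geq2$ with $(n,m)\neq(3,2)$. There is a primitive form
$F\in\Z[x,y]$ of degree $n$ and nonzero discriminant such that
$z^m=F(x,y)$ has no integer solution with $\gcd(x,y)=1$. If
$\gcd(n,m)=1$, then $F$ can be chosen so that there is a nonzero real
solution, and a solution with $(x,y)$ primitive over every $\Z_\ell$.
\end{thm}

\begin{proof}
Suppose that a prime $\ell$ divides both $n$ and $m$. Take a prime
$p\equiv1\pmod\ell$ and an integer $c$ which is not an $\ell$-th power
modulo $p$, and put $F=cx^n+py^n$. Let $x$ and $y$ be coprime. If
$p\nmid x$, then $F(x,y)$ is not an $\ell$-th power modulo $p$. If
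$p\mid x$, then $v_p(F(x,y))=1$. So there is no solution.

Now let $\gcd(n,m)=1$. We claim that there are an integral form $G$ of
degree $n$ and nonzero discriminant with $G(1,0)=1$, a prime $p$, and
an integer $b$, such that
\begin{description}
\item[(a)] $G$ has no zero in $\PP^1(\F_p)$;
\item[(b)] no solution of $z^m=G(X,Y)$ with $\gcd(X,Y)=1$ has $X\equiv
bY\pmod p$.
\end{description}

If $n\geq3$, our hypotheses give $n(1-1/m)>2$. Take $G=X^n-2Y^n$. By
the finiteness theorem of Darmon and Granville \cite[Theorem $1'$]{DG},
there are finitely many coprime solutions. Since $X^n-2$ is
irreducible, Chebotarev's theorem provides infinitely many primes
satisfying (a). Each solution rules out at most one $b$ modulo $p$, so
(b) can be arranged once $p$ exceeds the number of solutions.

If $n=2$, then $m$ is odd. Take $G=X^2+Y^2$ and $p\equiv-1\pmod{4m}$,
so that (a) holds. In a coprime solution $X$ and $Y$ have opposite
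parity, so $X+iY$ and $X-iY$ are coprime in $\Z[i]$. Every unit of
$\Z[i]$ is an $m$-th power, and hence so is $X+iY$. The group
$\F_p[i]^\times/\F_p^\times$ is cyclic of order $p+1$, which is
divisible by $m$, and its nontrivial elements are the classes of the
$b+i$. Choosing one which is not an $m$-th power gives (b). This proves
the claim.

Put $F(x,y)=G(px+by,y)$. Then $F(1,0)=p^n$, while $F(0,1)$ is prime to
$p$ by (a). So $F$ is primitive, and there is a real solution. For each
prime $\ell$, one of the vectors $P=(1,0)$ and $P=(0,1)$ gives a unit
$u=F(P)\in\Z_\ell^\times$. If $nj\equiv-1\pmod m$, then
$F(u^jP)=u^{nj+1}$ is an $m$-th power. This gives the local solutions.

Suppose finally that $F(x,y)=z^m$ with $\gcd(x,y)=1$. If $p\nmid y$,
then $(px+by,y)$ is a coprime pair which contradicts (b). If $y=py'$,
then $F(x,y)=p^nG(x+by',y')$ has $p$-adic valuation exactly $n$, by
(a). This is impossible because $m\nmid n$.
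\end{proof}

\end{document}
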